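\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OF}{\Omega_{F}}
\newcommand{\OS}{\Omega_{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\mx}{\mathcal{X}}
\newcommand{\my}{\mathcal{Y}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\mv}{\mathcal{V}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\BMO}{\mathrm{BMO}}
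\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Fluid-rigid body problems in $\BMO^{-1}$]{Well-posedness in $\BMO^{-1}$ for Incompressible Fluid-Rigid Body Problems in a Bounded Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider finitely many rigid bodies moving in a viscous incompressible fluid inside a bounded container, with no-slip boundary conditions. We show that the Carleson estimates of Koch and Tataru hold for the linearized system, and that they characterize the initial data in $\BMO^{-1}$. We deduce global existence, uniqueness and exponential decay for the nonlinear problem when the initial momentum is small in $\BMO^{-1}$. For more regular data the solution has maximal $L^p$-$L^q$ regularity, for all $p,q\in(1,\infty)$. Finally, continuous dependence on the data fails in $B^{-1}_{\infty,s}$ for every $s>2$.
\end{abstract}

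\maketitle

\section{Introduction and main results}

This paper is concerned with the roughest initial data allowed in the small data theory of rigid bodies immersed in a viscous fluid. For one body in a bounded domain of $\R^3$, Maity and Tucsnak \cite{MT18} obtained global solutions for data which are small in $B^{2(1-1/p)}_{q,p}$, provided that $\frac1p+\frac3{2q}\leqslant\frac32$. We replace these spaces by the space $\BMO^{-1}$ of Koch and Tataru \cite{KT}, we remove the condition on $p$ and $q$, and we show in two ways that $\BMO^{-1}$ is the natural limit. To our knowledge the result is new even when there is no body, that is, for the Navier-Stokes equations in a bounded domain with the no-slip condition.

We begin with the model. Let $\Omega\subset\R^d$, $d\geqslant2$, be a smooth bounded domain. At time $0$ the bodies occupy smooth domains $S_1,\dots,S_N$, $N\geqslant0$, whose closures are pairwise disjoint and contained in $\Omega$. We put $\OS=\bigcup_k S_k$ and we assume that $\OF=\Omega\setminus\overline{\OS}$ is connected. The initial density $\rho_0$ equals $1$ in $\OF$ and lies between two positive constants in $\OS$. At time $t$ the $k$-th body occupies $S_k(t)=g_k(t)S_k$, where $g_k(t)$ is a rigid displacement, and the fluid occupies the remaining part $\OF(t)$ of $\Omega$. The density $\rho$ equals $1$ in $\OF(t)$, and $\rho(t,g_k(t)y)=\rho_0(y)$ for $y\in S_k$. After rescaling time, the viscosity is $1$. The velocity $u$, which is defined in the whole of $\Omega$, and the pressure $\pi$ satisfy
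\begin{equation}\label{sys}
\begin{aligned}
&\partial_tu+(u\cdot\nabla)u-\dv\sigma(u,\pi)=0,\quad \dv u=0&&\text{in }\OF(t),\\
&u=0&&\text{on }\partial\Omega,\\
&u(t,g_k(t)y)=\partial_tg_k(t)y,\quad g_k(0)y=y&&\text{for }y\in\overline{S_k},\\
&\int_{S_k(t)}\rho\,\big(\partial_tu+(u\cdot\nabla)u\big)\cdot\zeta=-\int_{\partial S_k(t)}\sigma(u,\pi)n\cdot\zeta\quad&&\text{for all rigid fields }\zeta.
\end{aligned}
\end{equation}
Here $\sigma(u,\pi)=2\varepsilon(u)-\pi I$ and $\varepsilon(u)=\frac12(\nabla u+\nabla u^\top)$. A field $\zeta$ is rigid if $\varepsilon(\zeta)=0$, and $n$ is the unit normal pointing out of the fluid. The last line of \eqref{sys} is the balance of linear and angular momentum. Our conventions are $(\nabla u)_{ij}=\partial_ju_i$ and $(\dv F)_i=\sum_j\partial_jF_{ij}$, and $\|\cdot\|_q$ is the $L^q$ norm in the space variable.

The linearization of \eqref{sys} at rest is governed by the fluid-structure operator of \cite{T03,TT04}. For $1<q<\infty$ let
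\begin{align*}
\bH^q&=\{v\in L^q(\Omega)^d\mid \dv v=0\text{ in }\Omega,\ \varepsilon(v)=0\text{ in }\OS,\ v\cdot n=0\text{ on }\partial\Omega\},\\
\bD^q&=\{v\in\bH^q\cap W^{1,q}_0(\Omega)^d\mid v|_{\OF}\in W^{2,q}(\OF)^d\},
\end{align*}
and let $(v,\varphi)=\int_\Omega\rho_0\,v\cdot\varphi$. The operators $\bP:L^q(\Omega)^d\to\bH^q$ and $\bA:\bD^q\to\bH^q$ are defined by
\[
(\bP f,\varphi)=(f,\varphi),\qquad
(\bA v,\varphi)=-\int_{\OF}\Delta v\cdot\varphi+2\int_{\partial\OS}\varepsilon(v|_{\OF})n\cdot\varphi|_{\OS}\qquad(\varphi\in\bH^{q'}).
\]
With this sign, $(\bA v,\varphi)=2\int_{\OF}\varepsilon(v):\varepsilon(\varphi)=\int_\Omega\nabla v:\nabla\varphi$ when $\varphi$ also belongs to $W^{1,q'}_0(\Omega)^d$. The linear problem that we study is
\begin{equation}\label{lin}
\partial_tv+\bA v=\bP(\dv F+f),\qquad \rho_0v(0)=m_0,
\end{equation}
where $F$ is a matrix field on $\OF$.

Analyticity of the fluid-structure semigroup was proved in a Hilbert setting in \cite{T03,TT04}, and $L^q$ results for $\Omega=\R^3$ were given in \cite{WX,GGH}. In bounded domains, \cite{MT18} established maximal $L^p$-$L^q$ regularity and exponential stability for $1<p,q<\infty$. Brandt and Roy \cite{BR} strengthened maximal regularity to a bounded $H^\infty$-calculus. For $\Omega=\R^3$, global solutions were constructed in \cite{EMT} for a ball and data small in $L^3$, and in \cite{MT23} for an arbitrary shape and smoother data. In all these works $q$ is finite. Our linear result concerns the endpoint $q=\infty$, and we need some notation to state it.

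The space $\BMO^{-1}$ consists of the distributions $m_0=\dv\Phi$ with $\Phi\in\BMO(\R^d)^{d\times d}$, normed by the infimum of $\|\Phi\|_{\BMO}$. It contains $L^d(\R^d)$, $L^{d,\infty}(\R^d)$ and all the critical spaces $\dot B^{-1+d/q}_{q,\infty}(\R^d)$ with $q<\infty$. Its elements act on $H^1_0(\Omega)^d$ by $\langle m_0,\varphi\rangle=-\int\Phi:\nabla\varphi$. Following \cite{KT}, and extending functions by zero in space, we set
\begin{align*}
\|v\|_{\mx_T}&=\sup_{0<t<T}t^{1/2}\|v(t)\|_\infty+\sup_{x,\ R^2\leqslant T}\Big(R^{-d}\int_0^{R^2}\!\!\int_{B(x,R)}|v|^2\Big)^{1/2},\\
\|F\|_{\my_T}&=\sup_{0<t<T}t\,\|F(t)\|_\infty+\sup_{x,\ R^2\leqslant T}R^{-d}\int_0^{R^2}\!\!\int_{B(x,R)}|F|.
\end{align*}

\begin{definition}
Let $m_0\in\BMO^{-1}$ and let $F$, $f$ be integrable. A weak solution of \eqref{lin} on $(0,T)$ is a function $v\in L^1(0,T;\bH^q)$, for some $q>1$, such that
\begin{equation}\label{weak}
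(v(t),\varphi)+\int_0^t(v,\bA\varphi)=\langle m_0,\varphi\rangle-\int_0^t\!\!\int_{\OF}F:\nabla\varphi+\int_0^t(f,\varphi)
\end{equation}
for all $\varphi\in\bigcap_{s<\infty}\bD^s$ and almost all $t$.
\end{definition}

Here is the first main result.

\begin{theorem}\label{th:lin}
\begin{enumerate}
\item[(i)] For all $m_0\in\BMO^{-1}$ and $F\in\my_1$, problem \eqref{lin} with $f=0$ has a unique weak solution on $(0,1)$, and
\[
\|v\|_{\mx_1}\leqslant C\big(\|m_0\|_{\BMO^{-1}}+\|F\|_{\my_1}\big).
\]
\item[(ii)] Conversely, let $v:(0,1]\to\bH^2$ satisfy $v(t)=e^{-(t-s)\bA}v(s)$ for $0<s<t\leqslant1$, and $\|v\|_{\mx_1}<\infty$. Then $v$ is the weak solution with $F=f=0$ for some $m_0$ such that $\|m_0\|_{\BMO^{-1}}\leqslant C\|v\|_{\mx_1}$.
\item[(iii)] The semigroup is analytic on $\bH^\infty=\bH^2\cap L^\infty(\Omega)^d$, in the sense that
\[
\|e^{-t\bA}v_0\|_\infty+t\|\bA e^{-t\bA}v_0\|_\infty\leqslant C\|v_0\|_\infty\qquad(v_0\in\bH^\infty,\ 0<t\leqslant1).
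\]
\end{enumerate}
\end{theorem}

The proof in \cite{KT} relies on the Oseen kernel and on the fact that the Leray projector commutes with the Laplacian. Neither is available near a no-slip boundary. For the Navier-Stokes equations with such a boundary, critical Besov spaces with $q<\infty$ are treated for instance in \cite{Amann,CJ}, whereas the $\BMO^{-1}$ result of \cite{YZ} concerns a Neumann condition. We start from the whole space solution of \cite{KT} and we correct first its normal trace and then its tangential trace. Both correctors are concentrated near $\partial\OF$, as measured by a Morrey norm of codimension one, and this concentration alone implies the Carleson condition. The velocities of the bodies are then found from a Volterra equation.

We turn to the nonlinear problem. Throughout the paper we fix
\[
r=4d,\qquad \beta=\frac1{2r}.
\]
A \emph{strong solution} of \eqref{sys} on $(0,T)$ is a solution with the following properties. The $g_k$ are continuous on $[0,T)$, and the bodies touch neither each other nor $\partial\Omega$. For each compact interval $I\subset(0,T)$ we have $g_k\in W^{2,r}(I)$ and $u\in W^{1,r}(I\times\Omega)$, and $\nabla^2u$, $\nabla\pi$ are in $L^r$ on the fluid part of $I\times\Omega$. Let
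\[
\mv=\{\varphi\in C_c^\infty(\Omega)^d\mid\dv\varphi=0,\ \varepsilon(\varphi)=0\text{ near }\overline{\OS}\}.
\]
We say that the solution has \emph{initial momentum} $m_0$ if
\begin{equation}\label{ic}
\lim_{t\to0}\int_\Omega\rho(t)u(t)\cdot\varphi=\langle m_0,\varphi\rangle\qquad(\varphi\in\mv).
\end{equation}
An initial velocity $u_0\in\bH^q$ corresponds to $m_0=\rho_0u_0$, extended by zero. In general no compatibility condition is imposed on $m_0$, and only its action on $\mv$ matters. We denote by $\eta_0>0$ the smallest eigenvalue of $\bA$.

\begin{theorem}\label{th:nl}
Let $\eta\in(0,\eta_0)$. There are $\gamma_0,\gamma_1,C>0$, depending only on $\eta$, $\rho_0$ and the initial geometry, with the following properties.
\begin{enumerate}
\item[(i)] If $\|m_0\|_{\BMO^{-1}}\leqslant\gamma_0$, then \eqref{sys}, \eqref{ic} has a strong solution on $(0,\infty)$, and
\[
\|u\|_{\mx_1}+\sup_{t\geqslant1}e^{\eta t}\|u(t)\|_\infty+\sup_{t>0,\ k,\ y\in S_k}|g_k(t)y-y|\leqslant C\|m_0\|_{\BMO^{-1}}.
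\]
\item[(ii)] If $m_0=m_1+m_2$, where $\|m_1\|_{\BMO^{-1}}\leqslant\gamma_0$ and $m_2$ is any bounded field with compact support, then \eqref{sys}, \eqref{ic} has a strong solution on some interval $(0,T)$.
\item[(iii)] These solutions satisfy $\lim_{T\to0}\|u\|_{\mx_T}\leqslant\gamma_1$. Two strong solutions with this property and the same initial momentum coincide, up to a function of time in the pressure.
\item[(iv)] Every strong solution of \eqref{sys} such that $\|u\|_{\mx_T}<\infty$ for some $T>0$ has an initial momentum in $\BMO^{-1}$.
\end{enumerate}
\end{theorem}

In the next statement $v$ is the velocity transported to the initial configuration, as in \eqref{piola} below, and
\[
\|v\|_{\bW}=\|e^{\eta t}v\|_{W^{1,p}(0,\infty;\bH^q)}+\|e^{\eta t}v\|_{L^p(0,\infty;\bD^q)}.
\]

\begin{theorem}\label{th:pq}
Let $1<p,q<\infty$ and $\eta\in(0,\eta_0)$. There are $\gamma_2\in(0,\gamma_0]$ and $C>0$ with the following property. If $u_0\in(\bH^q,\bD^q)_{1-1/p,p}$ and $\|\rho_0u_0\|_{\BMO^{-1}}\leqslant\gamma_2$, then the global solution with initial momentum $\rho_0u_0$ satisfies
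\[
\|v\|_{\bW}\leqslant C\|u_0\|_{(\bH^q,\bD^q)_{1-1/p,p}}.
\]
\end{theorem}

\begin{remark}
The interpolation space above is the space of compatible data of class $B^{2(1-1/p)}_{q,p}$ used in \cite{MT18}. If $d=3$ and $\frac1p+\frac3{2q}\leqslant\frac32$, then $B^{2(1-1/p)}_{q,p}(\OF)$ embeds in $L^{3,\infty}(\OF)$, so that its norm controls the $\BMO^{-1}$ norm. Hence Theorem \ref{th:pq} contains the global existence result of \cite{MT18}. It requires no relation between $p$ and $q$, and the Besov norm of $u_0$ may be arbitrarily large.
\end{remark}

The last result shows that the estimate in Theorem \ref{th:nl}(i) is false in the weaker critical norms of $B^{-1}_{\infty,s}$, $s>2$. For the Navier-Stokes equations in $\R^d$, results of this type are due to Bourgain and Pavlovi\'c \cite{BP}, Germain \cite{Ger} and Yoneda \cite{Yon}, whose mechanism we borrow.

\begin{theorem}\label{th:ill}
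There are $t_0>0$ and divergence free fields $u_0^n\in C_c^\infty(\OF)^d$ such that $\|u_0^n\|_{\BMO^{-1}}\leqslant\gamma_0$ and $u_0^n\to0$ in $B^{-1}_{\infty,s}(\R^d)$ for every $s\in(2,\infty]$, whereas the corresponding global solutions satisfy $\liminf_n\|u^n(t_0)\|_2>0$.
\end{theorem}

\begin{remark}
Some restriction is to be expected in Theorem \ref{th:nl}(iii), since on the torus uniqueness fails for large data in $\BMO^{-1}$ \cite{CP}. Unbounded containers are not considered in this paper.
\end{remark}

The paper is organized as follows. Section \ref{sec:back} collects the known results that we use. Section \ref{sec:A} deals with $\bA$ in Lebesgue spaces and proves Theorem \ref{th:lin}(iii). The rest of Theorem \ref{th:lin} is proved in Section \ref{sec:carl}, and it is combined with maximal regularity in Section \ref{sec:max}. Theorems \ref{th:nl}, \ref{th:pq} and \ref{th:ill} are proved in Section \ref{sec:nl}.

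\section{Some background on $\BMO^{-1}$ and on the Stokes operator}\label{sec:back}

Let $\Pi$ be the Leray projector of $\R^d$. The following estimate is the linear part of \cite{KT}.

\begin{theorem}[Koch and Tataru]\label{th:KT}
For $m_0\in\BMO^{-1}$ and $F\in\my_\infty$ on $(0,\infty)\times\R^d$, the function
\begin{equation}\label{U}
U(t)=e^{t\Delta}\Pi m_0+\int_0^te^{(t-s)\Delta}\Pi\dv F(s)\,ds
\end{equation}
satisfies $\|U\|_{\mx_\infty}\leqslant C(\|m_0\|_{\BMO^{-1}}+\|F\|_{\my_\infty})$.
\end{theorem}

By a covering argument, extension by zero in time maps $\my_T$ into $\my_\infty$ with a norm depending only on $d$.

The next statement combines the extension theorem of Jones \cite{Jones} with the fact that the $\BMO$ seminorm of a domain may be tested on balls far from the boundary \cite{Sta}.

\begin{theorem}\label{th:Jones}
If the mean oscillation of a function is at most $1$ on every ball $B$ with $2B\subset\OF$, then this function has an extension to $\R^d$ whose $\BMO$ seminorm is at most $C(\OF)$.
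\end{theorem}

Let $P$ be the Helmholtz projector of $\OF$ onto $L^q_\sigma=L^q_\sigma(\OF)$. Let $A=-P\Delta$ be the Stokes operator, with domain $D(A_q)=L^q_\sigma\cap W^{1,q}_0\cap W^{2,q}$. Elements of $L^q_\sigma$ are extended by zero, and $Pf$ means $P(f|_{\OF})$. We write $[\,\cdot\,]_{1/2}$ for the H\"older seminorm of order $1/2$ on $\OF$.

\begin{theorem}\label{th:Stokes}
\begin{enumerate}
\item[(a)] \textup{(Fr\"ohlich \cite{Fro})} Let $1<p,q<\infty$ and let $w$ be a Muckenhoupt weight for the exponent $q$. For $|\arg\lambda|\leqslant3\pi/4$, the function $z=(\lambda+A)^{-1}Pf$ satisfies
\[
|\lambda|\,\|z\|_{L^q(w)}+\|\nabla^2z\|_{L^q(w)}\leqslant C_w\|f\|_{L^q(w)},
\]
where the norms are taken on $\OF$. Moreover, $A$ has maximal $L^p$-regularity on $L^q_\sigma$.
\item[(b)] \textup{(Abe and Giga \cite{AG})} For $z_0\in L^2_\sigma\cap L^\infty$ and $0<t\leqslant1$, the function $z(t)=e^{-tA}z_0$ satisfies
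\[
\|z(t)\|_\infty+t^{1/2}\|\nabla z(t)\|_\infty+t\|\nabla^2z(t)\|_\infty+t\|\partial_tz(t)\|_\infty\leqslant C\|z_0\|_\infty
\]
on $\OF$. In particular $[\nabla z(t)]_{1/2}\leqslant Ct^{-3/4}\|z_0\|_\infty$.
\end{enumerate}
\end{theorem}

By the Dunford integral, and by letting $\lambda\to+\infty$, part (a) gives
\begin{equation}\label{wsg}
\|Pf\|_{L^q(w)}+\|e^{-tA}Pf\|_{L^q(w)}+t\|\nabla^2e^{-tA}Pf\|_{L^q(w)}\leqslant C_w\|f\|_{L^q(w)}\qquad(t>0).
\end{equation}
We shall use \eqref{wsg} through the Morrey norm
\[
\|f\|_{\mm}=\sup_{x\in\R^d,\ R>0}\Big(R^{1-d}\int_{\OF\cap B(x,R)}|f|^r\Big)^{1/r}.
\]
The passage from weights to Morrey norms goes back to \cite{CF}. The version below needs no information on how $C_w$ depends on $w$.

\begin{lemma}\label{lem:morrey}
Consider a family of pairs $(f,g)$. Assume that for every weight $w$ in the Muckenhoupt class $\mathcal A_1$ there is $C_w$ such that $\|f\|_{L^r(w)}\leqslant C_w\|g\|_{L^r(w)}$ for all the pairs. Then there is $C$ such that $\|f\|_{\mm}\leqslant C\|g\|_{\mm}$ for all the pairs.
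\end{lemma}

\begin{proof}
The weights $w_{x,R}(y)=R^{1-d}(1+|y-x|/R)^{1/2-d}$ all have the same $\mathcal A_1$ constant. Summation over dyadic annuli gives $\int_{\OF}|g|^rw_{x,R}\leqslant C\|g\|_{\mm}^r$. If the conclusion fails, there are pairs $(f_j,g_j)$, points $x_j\in\OF$ and radii $R_j\leqslant\operatorname{diam}\Omega$ with $\|g_j\|_{\mm}<\infty$ and $\int_{\OF}|f_j|^rw_{x_j,R_j}>4^j\|g_j\|_{\mm}^r$. Since $w_{x,R}(y)\leqslant R^{1/2}|y-x|^{1/2-d}$, the sum $w=\sum_j2^{-j}w_{x_j,R_j}$ is locally integrable, and so it belongs to $\mathcal A_1$. But
\[
\|f_j\|^r_{L^r(w)}>2^j\|g_j\|^r_{\mm}\geqslant C^{-1}2^j\|g_j\|^r_{L^r(w)}\quad\text{for all }j,
\]
which contradicts the assumption.
\end{proof}

Let $\delta(x)=\operatorname{dist}(x,\partial\OF)$. Since $\partial\OF$ is smooth and compact, the set $\{\delta<\varrho\}\cap\OF\cap B(x,R)$ has measure at most $C\varrho R^{d-1}$. Therefore
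\begin{equation}\label{layer}
\|\mathbf 1_{\{\delta<\sqrt t\}}\|_{\mm}\leqslant Ct^{\beta},\qquad \|(t+\delta^2)^{-1/2}\|_{\mm}\leqslant C\sum_{j\geqslant0}(4^jt)^{-1/2+\beta}\leqslant Ct^{-1/2+\beta}.
\end{equation}
By H\"older's inequality, $R^{-d}\int_{\OF\cap B(x,R)}|z|^2\leqslant CR^{-4\beta}\|z\|_{\mm}^2$. Integration in time gives the implication on which our construction rests:
\begin{equation}\label{MtoC}
\|z(t)\|_{\mm}\leqslant t^{-1/2+\beta}\ \ (0<t<1)\quad\Longrightarrow\quad \sup_{x,\ R\leqslant1}R^{-d}\int_0^{R^2}\!\!\int_{\OF\cap B(x,R)}|z|^2\leqslant C.
\end{equation}

\section{The operator $\bA$ in Lebesgue spaces}\label{sec:A}

\subsection{Reformulation of the linear system}
Let $\zeta_1,\dots,\zeta_M$, with $M=Nd(d+1)/2$, be a basis of the fields on $\OS$ which are rigid in each $S_k$. For $v\in\bH^q$ define $\xi(v)\in\R^M$ by $v|_{\OS}=\sum_i\xi_i(v)\zeta_i$. The kernel of $\xi$ is $L^q_\sigma$.

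A rigid field is the divergence of a skew-symmetric polynomial matrix. Cutting off this matrix, we find $W_i\in\mv$ with $W_i=\zeta_i$ in $\OS$. Thus
\[
\bD^q=D(A_q)\oplus\operatorname{span}\{W_i\}.
\]
Subtracting $\sum_i\xi_i(v)W_i$ from $v$, we also see that $\mv$ is dense in $\bH^q$ and in $\bH^2\cap H^1_0$.

Put $E_i=W_i-PW_i$. This field equals $\zeta_i$ in $\OS$, and in $\OF$ it is the gradient of a function in $C^\infty(\overline{\OF})$, the Kirchhoff potential. The sum $\bH^q=L^q_\sigma\oplus\operatorname{span}\{E_i\}$ is orthogonal for $(\cdot,\cdot)$, which shows that $\bP$ and $\bA$ are well defined. The Gram matrix $\bK=((E_i,E_j))_{i,j}$ is positive definite, and $(v,E_j)=(\bK\xi(v))_j$ for $v\in\bH^q$.

For $v\in\bD^q$ we have $\Delta v=\dv(\nabla v-\nabla v^\top)$ in $\OF$, where $\nabla E_j$ is symmetric. Hence $\int_{\OF}\Delta v\cdot E_j=\int_{\partial\OF}(\nabla v-\nabla v^\top)n\cdot E_j$, with traces taken from $\OF$. By the trace and interpolation inequalities,
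\begin{equation}\label{AE}
|(\bA v,E_j)|\leqslant C\|\nabla v\|_{L^1(\partial\OF)}\leqslant C\|v\|_q^{\frac12-\frac1{2q}}\|v\|_{\bD^q}^{\frac12+\frac1{2q}}.
\end{equation}
If we write $v=z+\sum_i\xi_iW_i$ with $\xi=\xi(v)$, then the equation $\partial_tv+\bA v=\bP f$ is equivalent to
\begin{equation}\label{split}
(\bK\xi')_j=(f-\bA v,E_j),\qquad \partial_tz+Az=Pf+\sum_i\big(\xi_iP\Delta W_i-\xi_i'PW_i\big).
\end{equation}

The next result was proved in \cite{MT18} for $d=3$ and $N=1$. We recall the argument, which applies to all $d$ and $N$.

\begin{proposition}\label{pr:MR}
The operator $\bA$ is self-adjoint and positive definite on $\bH^2$, with compact resolvent. For $1<p,q<\infty$, the operator $-\bA$ generates an analytic semigroup on $\bH^q$. For $0\leqslant\eta<\eta_0$, the solution of $\partial_tv+\bA v=\bP f$, $v(0)=v_0$ satisfies
\[
\|v\|_{\bW}\leqslant C\big(\|v_0\|_{(\bH^q,\bD^q)_{1-1/p,p}}+\|e^{\eta t}f\|_{L^p(0,\infty;L^q)}\big).
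\]
\end{proposition}

\begin{proof}
Replacing $\bA$ by $P\bA$ amounts to dropping $(\bA v,E_j)$ in \eqref{split}. The first equation then determines $\xi$, and the second one is a Stokes system. So $P\bA$, with domain $\bD^q$, is closed and has maximal regularity on bounded intervals. By \eqref{AE}, $\bA-P\bA$ has relative bound zero, and therefore $\bA$ has maximal regularity as well \cite{KW}. The resolvent is compact, and by Sobolev embedding the eigenfunctions belong to every $\bD^s$. Thus the spectrum does not depend on $q$. On $\bH^2$ the operator is symmetric, hence self-adjoint, and $(\bA v,v)=\|\nabla v\|_2^2$. So $\eta-\bA$ generates an exponentially stable semigroup, and maximal regularity extends to $(0,\infty)$ by \cite{Dore}.
\end{proof}

It follows that \emph{weak solutions are unique}. Indeed, testing \eqref{weak} with an eigenfunction shows that the difference $v$ of two solutions is orthogonal to it for almost all $t$. For large $k$, the field $\bA^{-k}v(t)$ belongs to $\bH^2$ and is orthogonal to all eigenfunctions, so it vanishes.

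\subsection{Analyticity on bounded fields}
The following proposition contains Theorem \ref{th:lin}(iii).

\begin{proposition}\label{pr:infty}
For $v_0\in\bH^\infty$ and $0<t\leqslant1$, the function $v(t)=e^{-t\bA}v_0$ satisfies
\[
\|v(t)\|_\infty+t\|\partial_tv(t)\|_\infty+t^{3/4}[\nabla v(t)]_{1/2}\leqslant C\|v_0\|_\infty.
\]
\end{proposition}

\begin{proof}
Let $\|v_0\|_\infty=1$. Analyticity on $\bH^2$, together with \eqref{split} and \eqref{AE} for $q=2$, gives $|\xi|\leqslant C$, $|\xi'|\leqslant Ct^{-3/4}$ and $|\xi''|\leqslant Ct^{-7/4}$. Hence $\partial_tz+Az=G$, where $\|G\|_\infty\leqslant Ct^{-3/4}$, $\|\partial_tG\|_\infty\leqslant Ct^{-7/4}$ and $\|z(0)\|_\infty\leqslant C$. Duhamel's formula and Theorem \ref{th:Stokes}(b) give $\|z(t)\|_\infty+t^{3/4}[\nabla z(t)]_{1/2}\leqslant C$. Finally, each term on the right of
\[
\partial_tz(t)=-Ae^{-tA/2}z(t/2)+e^{-tA/2}G(t/2)+\int_{t/2}^te^{-(t-s)A}\partial_sG(s)\,ds
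\]
is bounded by $C/t$.
\end{proof}

\section{Carleson estimates for the linearized system}\label{sec:carl}

\subsection{The boundary layer operator}
For $g\in L^\infty(\partial\OF)^d$ and $\tau>0$ we define $K(\tau)g\in L^r_\sigma$ by
\[
\int_{\OF}K(\tau)g\cdot\varphi=\int_{\partial\OF}g\cdot\partial_ne^{-\tau A}P\varphi\qquad(\varphi\in L^{r'}(\OF)^d).
\]
Note that $K(\tau)=e^{-\tau A/2}K(\tau/2)$.

\begin{lemma}\label{lem:K}
If $\|g\|_\infty\leqslant1$, $0<\tau\leqslant1$ and $x\in\OF$, then
\[
\|K(\tau)g\|_{\mm}\leqslant C\tau^{-1+\beta},\qquad
|K(\tau)g(x)|\leqslant\frac C\tau\min\Big\{\frac{\delta(x)}{\sqrt\tau},\Big(\frac{\tau}{\delta(x)^2}\Big)^{\beta}\Big\}.
\]
\end{lemma}

\begin{proof}
Put $k(\tau)=K(\tau)g$.

\emph{Step 1: the Morrey bound.} Let $w\in\mathcal A_1$ and $\phi=e^{-\tau A}P\varphi$. We apply the one-dimensional inequality $|h'(0)|\leqslant C\int_0^\varrho(|h''|+\varrho^{-2}|h|)$ on the normal segments issuing from $\partial\OF$, with $\varrho$ a small fixed multiple of $\sqrt\tau$. We then use H\"older's inequality and \eqref{wsg} in $L^{r'}(w^{1-r'})$. This gives
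\[
\int_{\partial\OF}|\partial_n\phi|\leqslant C\int_{\OF\cap\{\delta<\sqrt\tau\}}\big(|\nabla^2\phi|+\tau^{-1}|\phi|\big)
\leqslant\frac{C_w}\tau\|\mathbf 1_{\{\delta<\sqrt\tau\}}\|_{L^r(w)}\|\varphi\|_{L^{r'}(w^{1-r'})}.
\]
By duality, $\|k(\tau)\|_{L^r(w)}\leqslant C_w\tau^{-1}\|\mathbf 1_{\{\delta<\sqrt\tau\}}\|_{L^r(w)}$. By \eqref{wsg}, the same bound holds for $\tau\nabla^2k(\tau)=\tau\nabla^2e^{-\tau A/2}k(\tau/2)$. Lemma \ref{lem:morrey} and \eqref{layer} yield
\begin{equation}\label{kM}
\|k(\tau)\|_{\mm}+\tau\|\nabla^2k(\tau)\|_{\mm}\leqslant C\tau^{-1+\beta}.
\end{equation}

\emph{Step 2: points near the boundary.} Since $r>d$, Sobolev's inequality at the scale $R=\sqrt\tau$ gives
\[
|\nabla k(\tau,x)|\leqslant CR^{-1/r}\big(R^{-1}\|k(\tau)\|_{\mm}+R\|\nabla^2k(\tau)\|_{\mm}\big)\leqslant C\tau^{-3/2}\qquad(x\in\OF).
\]
As $k(\tau)$ vanishes on $\partial\OF$, we get $|k(\tau,x)|\leqslant C\delta(x)\tau^{-3/2}$. This settles the case $\delta(x)\leqslant\sqrt\tau$.

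\emph{Step 3: points with $\delta(x)>\sqrt\tau$.} Let $R=\min\{\delta(x),1\}$ and $B=B(x,R)$. Then $\tau\leqslant R^2$, and $R$ is comparable with $\delta(x)$. By \eqref{kM},
\begin{equation}\label{kav}
R^{-d}\int_B|k(s)|\leqslant CR^{-2\beta}s^{-1+\beta}\quad(s\leqslant1),\qquad\text{so that}\qquad R^{-d}\int_0^{R^2}\!\!\int_B|k|\leqslant C.
\end{equation}
Let $\varphi\in C_c^\infty(B)^d$ be divergence free. The function $s\mapsto\int k(s)\cdot\varphi$ has derivative $\int k(s)\cdot\Delta\varphi$, and it tends to $\int_{\partial\OF}g\cdot\partial_n\varphi=0$ as $s\to0$. Hence the vorticity $\Theta=\nabla k-\nabla k^\top$, extended by zero to negative times, solves the heat equation in $\R\times B$. The interior estimate for caloric functions, with the derivative moved onto the kernel, and \eqref{kav} give $|\Theta|\leqslant CR^{-3}$ on $(0,R^2]\times\frac12B$. Since $\Delta k(\tau)=\dv\Theta(\tau)$, the interior estimate for the Laplacian gives
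\[
|k(\tau,x)|\leqslant CR^{-d}\int_B|k(\tau)|+CR\|\Theta(\tau)\|_{L^\infty(\frac12B)}\leqslant CR^{-2\beta}\tau^{-1+\beta}+CR^{-2}.
\]
The last term is dominated by the previous one because $\tau\leqslant R^2$.
\end{proof}

For time dependent $g$ we put $\mk g(t)=\int_0^tK(t-s)g(s)\,ds$. Formally, this is the Stokes flow which starts from rest and whose boundary value is the tangential part of $-g$. The $L^\infty$ bound in the next proposition is a variant of the maximum modulus estimate of \cite{CC}.

\begin{proposition}\label{pr:K}
If $\|g(t)\|_\infty\leqslant t^{-1/2}$ on $(0,1)$, then $\|\mk g\|_{\mx_1}\leqslant C$, and
\begin{equation}\label{Kweak}
(\mk g(t),\varphi)+\int_0^t(\mk g,\bA\varphi)=\int_0^t\!\!\int_{\partial\OF}g\cdot\partial_n\varphi\qquad(\varphi\in D(A_r)).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:K}, $\|\mk g(t)\|_{\mm}\leqslant C\int_0^t(t-s)^{-1+\beta}s^{-1/2}ds\leqslant Ct^{-1/2+\beta}$, so \eqref{MtoC} applies. The pointwise majorant in Lemma \ref{lem:K} is at most $C/\tau$, and its integral over $\tau\in(0,\infty)$ is a finite constant independent of $x$. Using the first fact for $s<t/2$ and the second for $s>t/2$, we get $\|\mk g(t)\|_\infty\leqslant Ct^{-1/2}$. Finally, $(\mk g,\bA\varphi)=(\mk g,A\varphi)$ because $\mk g$ takes values in $L^r_\sigma$. So \eqref{Kweak} follows from Fubini's theorem and from $\int_0^\tau e^{-sA}A\varphi\,ds=\varphi-e^{-\tau A}\varphi$.
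\end{proof}

\subsection{The Stokes system in a fixed domain}
In this subsection and the next one we assume that $\|m_0\|_{\BMO^{-1}}+\|F\|_{\my_1}\leqslant1$. Write $m_0=\dv\Phi$. We subtract from $\Phi$ its mean over $\Omega$, and we multiply the result by a fixed smooth cut-off function equal to $1$ near $\overline\Omega$. This does not change \eqref{weak}, so we may assume that $\Phi$ has compact support and that $\|\Phi\|_{\BMO}\leqslant C$. We extend $F$ by zero and define $U$ by \eqref{U}. Then
\begin{equation}\label{Uest}
\|U\|_{\mx_\infty}\leqslant C,\qquad\|e^{\tau\Delta}U(t)\|_\infty\leqslant C(t+\tau)^{-1/2},\qquad[U(t)]_{C^{1/2}(\R^d)}\leqslant Ct^{-3/4}.
\end{equation}
The first bound is Theorem \ref{th:KT}. So is the second, because $e^{\tau\Delta}U(t)$ is the value at time $t+\tau$ of the solution with force $F\mathbf 1_{(0,t)}$. The third follows from Duhamel's formula on $(t/2,t)$ and from the bound $[e^{\tau\Delta}\Pi\dv G]_{C^{1/2}}\leqslant C\tau^{-3/4}\|G\|_\infty$ for the Oseen kernel.

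The next lemma corrects the normal trace of $U$.

\begin{lemma}\label{lem:h}
Let $\nabla h(t)=U(t)-PU(t)$ in $\OF$. For $0<t\leqslant1$ we have $h(t)\in C^1(\overline{\OF})$ and
\[
\|\nabla h(t)\|_{\mm}\leqslant Ct^{-1/2+\beta},\qquad\|\nabla h(t)\|_\infty\leqslant Ct^{-1/2}.
\]
Consequently $\|PU\|_{\mx_1}\leqslant C$.
\end{lemma}

\begin{proof}
Fix $t$, and put $U_\tau=e^{\tau\Delta}U(t)$ and $\Theta_\tau=\nabla U_\tau-\nabla U_\tau^\top$. Then $\dv\Theta_\tau=\partial_\tau U_\tau$. By \eqref{Uest},
\[
\|\Theta_\tau\|_\infty\leqslant C\tau^{-1/2}(t+\tau)^{-1/2},\qquad\|\nabla\Theta_\tau\|_\infty\leqslant C\tau^{-3/4}t^{-3/4}.
\]
Hence the skew-symmetric matrix field
\[
\Psi(x)=-\int_0^{\delta(x)^2}\Theta_\tau(x)\,d\tau
\]
is Lipschitz on $\overline{\OF}$ and vanishes on $\partial\OF$. It is thus a limit in $W^{1,r}$ of skew-symmetric fields in $C_c^\infty(\OF)$, so that $\dv\Psi\in L^r_\sigma$. By the chain rule,
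\[
\dv\Psi=U(t)-b,\qquad b(x)=U_{\delta(x)^2}(x)+2\delta(x)\,\Theta_{\delta(x)^2}(x)\nabla\delta(x).
\]
It follows that $\nabla h(t)=(I-P)b$, with $|b|\leqslant C(t+\delta^2)^{-1/2}$. By \eqref{wsg} and Lemma \ref{lem:morrey}, $P$ is bounded for the norm of $\mm$. So the first estimate follows from \eqref{layer}.

The function $h=h(t)$ solves $\dv(\nabla h-U)=0$ in $\OF$, with $(\nabla h-U)\cdot n=0$ on $\partial\OF$. The local Schauder estimate for this Neumann problem shows that $h\in C^{1,1/2}(\overline{\OF})$. At the scale $R=\sqrt t$ it gives
\[
|\nabla h(x)|\leqslant C\Big(R^{-d/r}\|\nabla h\|_{L^r(\OF\cap B(x,R))}+\|U(t)\|_\infty+R^{1/2}[U(t)]_{1/2}\Big)\leqslant Ct^{-1/2}.
\]
The last assertion of the lemma follows from \eqref{MtoC} and \eqref{Uest}.
\end{proof}

\begin{proposition}\label{pr:D}
Let $V=PU$ and $v^D=V+\mk(V|_{\partial\OF})$. Then $\|v^D\|_{\mx_1}\leqslant C$, and $v^D$ satisfies \eqref{weak}, with $f=0$, for all $\varphi\in D(A_r)$.
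\end{proposition}

\begin{proof}
The estimate follows from Lemma \ref{lem:h} and Proposition \ref{pr:K}. Let $\varphi\in D(A_r)$. Its extension by zero is Lipschitz and divergence free in $\R^d$, and the Laplacian of this extension is the measure $\mathbf 1_{\OF}\Delta\varphi\,dx-\partial_n\varphi\,dS$. We test the equation of $U$ with mollifications of this extension. Since $U(s)$ is continuous and bounded by $Cs^{-1/2}$, $F$ is integrable and $\Phi\in L^2$, we can pass to the limit and obtain
\[
\int_{\OF}U(t)\cdot\varphi=\langle m_0,\varphi\rangle-\int_0^t\!\!\int_{\OF}F:\nabla\varphi+\int_0^t\Big(\int_{\OF}U\cdot\Delta\varphi-\int_{\partial\OF}U\cdot\partial_n\varphi\Big).
\]
For smooth $h$ we have
\[
\int_{\OF}\nabla h\cdot\Delta\varphi-\int_{\partial\OF}\nabla h\cdot\partial_n\varphi=-\int_{\OF}\nabla^2h:\nabla\varphi=\int_{\OF}\nabla\Delta h\cdot\varphi=0.
\]
By density, the left-hand side vanishes for all $h\in C^1(\overline{\OF})$. We may therefore replace $U$ by $V$ everywhere, which gives
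\[
(V(t),\varphi)+\int_0^t(V,\bA\varphi)=\langle m_0,\varphi\rangle-\int_0^t\!\!\int_{\OF}F:\nabla\varphi-\int_0^t\!\!\int_{\partial\OF}V\cdot\partial_n\varphi.
\]
It remains to add \eqref{Kweak}.
\end{proof}

\subsection{Coupling with the rigid bodies}

\begin{proof}[Proof of Theorem \ref{th:lin}(i)]
Uniqueness was shown in Section \ref{sec:A}. We look for the solution in the form
\begin{equation}\label{ansatz}
v=v^D+\sum_{i=1}^M\big(\xi_iE_i-\mk(\xi_iG_i)\big),\qquad G_i=PW_i|_{\partial\OF},
\end{equation}
with an unknown function $\xi:(0,1)\to\R^M$. For $\varphi\in D(A_r)$ we have $(E_i,\varphi)=0$ and
\[
(E_i,\bA\varphi)=\int_{\OF}\big(\nabla W_i:\nabla\varphi+PW_i\cdot\Delta\varphi\big)=\int_{\OF}\nabla E_i:\nabla\varphi+\int_{\partial\OF}G_i\cdot\partial_n\varphi.
\]
The first integral on the right vanishes because $E_i$ is a gradient in $\OF$. By \eqref{Kweak} and Proposition \ref{pr:D}, the field \eqref{ansatz} satisfies \eqref{weak} for all $\varphi\in D(A_r)$, as soon as $t^{1/2}\xi$ is bounded.

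It remains to impose \eqref{weak} for $\varphi=W_1,\dots,W_M$. Since $(E_i,W_j)=\bK_{ij}$, this is the Volterra equation
\[
\bK\xi(t)+\int_0^t\kappa(t-s)\xi(s)\,ds=\ell(t),
\]
where
\begin{align*}
\kappa_{ji}(\tau)&=(E_i,\bA W_j)-(K(\tau)G_i,W_j)-\int_0^\tau(K(s)G_i,\bA W_j)\,ds,\\
\ell_j(t)&=\langle m_0,W_j\rangle-\int_0^t\!\!\int_{\OF}F:\nabla W_j-(v^D(t),W_j)-\int_0^t(v^D,\bA W_j).
\end{align*}
As $\Omega$ is bounded, the norms of $\mx_1$ and $\my_1$ control the $L^2$ and $L^1$ norms in space-time, respectively. Hence $\|\ell\|_{L^2(0,1)}+\sup_t t^{1/2}|\ell(t)|\leqslant C$. By Lemma \ref{lem:K}, $|\kappa(\tau)|\leqslant C\tau^{-1+\beta}$. The $j$-fold convolution of $\bK^{-1}\kappa$ is then bounded by $C^j\tau^{j\beta-1}/\Gamma(j\beta)$. So the Neumann series converges, and the resolvent kernel is bounded by $C\tau^{-1+\beta}$ on $(0,1)$. We obtain a solution with
\[
\|\xi\|_{L^2(0,1)}+\sup_{0<t<1}t^{1/2}|\xi(t)|\leqslant C.
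\]
Since $E_i$ is bounded, this gives $\|\xi_iE_i\|_{\mx_1}\leqslant C$. The other terms of \eqref{ansatz} are bounded in $\mx_1$ by Propositions \ref{pr:K} and \ref{pr:D}.
\end{proof}

\subsection{Initial traces}

\begin{proof}[Proof of Theorem \ref{th:lin}(ii)]
Let $\|v\|_{\mx_1}=1$ and $Z(t)=\int_t^1v(s)\,ds$. Both $\partial_tZ=-v$ and $\bA Z=v-v(1)$ belong to $L^2(0,1;\bH^2)$. Hence $Z\in C([0,1];H^1_0)$ and $\|\nabla Z(0)\|_2\leqslant C$. For $\varphi\in\bD^2$,
\begin{equation}\label{trace}
(v(t),\varphi)+\int_0^t(v,\bA\varphi)=(v(1),\varphi)+2\int_{\OF}\varepsilon(Z(0)):\varepsilon(\varphi).
\end{equation}
We claim that $\nabla Z(0)$ has mean oscillation at most $C$ on every ball $B=B(x,R)$ with $2B\subset\OF$. For $R>1$ this follows from the $L^2$ bound. For $R\leqslant1$ we write
\[
Z(0)=Z(R^2)+Z_R(0),\qquad Z_R(t)=\int_t^{R^2}v(s)\,ds.
\]
Proposition \ref{pr:infty}, applied from time $t/2$, gives $[\nabla v(t)]_{1/2}\leqslant Ct^{-5/4}$. So $[\nabla Z(R^2)]_{1/2}\leqslant CR^{-1/2}$, and the oscillation of $\nabla Z(R^2)$ on $B$ is at most $C$.

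In $Q=(0,R^2)\times2B$, the field $Z_R(t)$ solves the stationary Stokes system with right-hand side $G(t)=v(t)-v(R^2)$. In particular $\Delta^2Z_R=\nabla\dv G-\Delta G$. By the definition of $\mx_1$,
\[
\int_Q\big(|G|^2+|\partial_tZ_R|^2+R^{-4}|Z_R|^2\big)\leqslant CR^d.
\]
Interior regularity for the bilaplacian gives $\int_0^{R^2}\!\int_B|\nabla^2Z_R|^2\leqslant CR^d$. By the parabolic trace inequality,
\[
\int_B|\nabla Z_R(0)|^2\leqslant C\int_0^{R^2}\!\!\int_B\big(|\partial_tZ_R|^2+|\nabla^2Z_R|^2+R^{-4}|Z_R|^2\big)\leqslant CR^d.
\]
This proves the claim.

By Theorem \ref{th:Jones}, $\varepsilon(Z(0))|_{\OF}$ extends to a symmetric matrix field $\Phi$ with $\|\Phi\|_{\BMO}\leqslant C$. Since $\varepsilon(\varphi)$ vanishes outside $\OF$, the right-hand side of \eqref{trace} equals $\langle m_0,\varphi\rangle$ with $m_0=\rho_0v(1)\mathbf 1_\Omega-2\dv\Phi$. The first term is bounded in $L^d(\R^d)$, so $\|m_0\|_{\BMO^{-1}}\leqslant C$.
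\end{proof}

\section{Maximal regularity for the system \eqref{lin} with rough data}\label{sec:max}

The motion of the bodies makes \eqref{sys} quasilinear, so we also have to control derivatives. For $T\leqslant1$, let $\bE_T$ be the Banach space of the functions
\begin{equation}\label{loc}
v\in W^{1,r}_{\rm loc}((0,T];\bH^r)\cap L^r_{\rm loc}((0,T];\bD^r)
\end{equation}
for which the following norm is finite:
\begin{gather*}
\|v\|_{\bE_T}=\|v\|_{\mx_T}+N_T(v)+\sup_{0<t<T}t^{1/4}|\xi(v(t))|,\\
N_T(v)=\|t^{3/2}\partial_tv\|_{L^r(0,T;L^r)}+\|t^{3/2}v\|_{L^r(0,T;\bD^r)}.
\end{gather*}
Let $\bF_T$ be the space of the pairs $(F,f)$ such that $F(t)\in W^{1,r}_0(\OF)$ for almost all $t$ and
\[
\|(F,f)\|_{\bF_T}=\|F\|_{\my_T}+\|t^{3/2}\dv F\|_{L^r(0,T;L^r)}+\|t^{3/4}f\|_{L^r(0,T;L^r)}<\infty.
\]
For $T=\infty$ we fix $\eta\in(0,\eta_0)$ and define the spaces in the same way, with
\begin{align*}
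\|v\|_{\bE_\infty}&=\|v\|_{\bE_1}+\|e^{\eta t}\partial_tv\|_{L^r(1,\infty;L^r)}+\|e^{\eta t}v\|_{L^r(1,\infty;\bD^r)},\\
\|(F,f)\|_{\bF_\infty}&=\|(F,f)\|_{\bF_1}+\|e^{\eta t}\dv F\|_{L^r(1,\infty;L^r)}+\|e^{\eta t}f\|_{L^r(1,\infty;L^r)}.
\end{align*}
For $t>1$ we read $-\int F:\nabla\varphi$ in \eqref{weak} as $(\dv F,\varphi)$. Sobolev's embedding in space-time gives $\sup_{t\geqslant1}e^{\eta t}\|v(t)\|_\infty\leqslant C\|v\|_{\bE_\infty}$.

The last term in the norm of $\bE_T$ requires the bodies to move more slowly than the bound $t^{-1/2}$ for the fluid would allow. The next lemma shows that this is automatic.

\begin{lemma}\label{lem:xi}
Let $T\leqslant1$. Let $v$ satisfy \eqref{loc} and the differential equation in \eqref{lin}, with $F(t)\in W^{1,r}_0(\OF)$. Then
\[
\sup_{0<t<T}t^{3/16}|\xi(v(t))|\leqslant C_T\big(\|v\|_{\mx_T}+N_T(v)+\|F\|_{\my_T}+\|tf\|_{L^r(0,T;L^r)}\big).
\]
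\end{lemma}

\begin{proof}
We may assume that the bracket equals $1$. We have $(\dv F,E_j)=-\int_{\OF}F:\nabla E_j$. So \eqref{split}, \eqref{AE} and Young's inequality give
\[
|\xi'|\leqslant C\big(\|F\|_\infty+\|f\|_r\big)+Ct^{-1-\beta}\big(t^{1/2}\|v\|_r+t^{3/2}\|v\|_{\bD^r}\big).
\]
Thus $\|t^{1+\beta}\xi'\|_{L^r(0,T)}\leqslant C$, and H\"older's inequality gives $|\xi(t)-\xi(T)|\leqslant Ct^{-3\beta}$. Finally, $|\xi(T)|\leqslant CT^{-1/2}$ and $3\beta\leqslant3/16$.
\end{proof}

\begin{theorem}\label{th:E}
Let $T\in(0,1]\cup\{\infty\}$, $m_0\in\BMO^{-1}$ and $(F,f)\in\bF_T$. Then \eqref{lin} has a unique weak solution. It satisfies the differential equation almost everywhere, and
\[
\|v\|_{\bE_T}\leqslant C_L\big(\|m_0\|_{\BMO^{-1}}+\|(F,f)\|_{\bF_T}\big),
\]
where $C_L$ does not depend on $T$.
\end{theorem}

\begin{proof}
The case $T<1$ reduces to $T=1$ by extending the data by zero. Let $T=1$ and assume that the data have norm at most $1$. Then $v=v_1+v_2$, where $v_1$ is given by Theorem \ref{th:lin}(i) and $v_2(t)=\int_0^te^{-(t-s)\bA}\bP f(s)\,ds$. Since $d/(2r)=1/8$, analyticity and the Gagliardo-Nirenberg inequality give
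\begin{equation}\label{smooth}
\|e^{-t\bA}v_0\|_\infty\leqslant Ct^{-1/8}\|v_0\|_r.
\end{equation}
By H\"older's inequality, $\|v_2(t)\|_\infty\leqslant Ct^{1/8-1/r}\leqslant C$. Hence $\|v\|_{\mx_1}\leqslant C$.

The function $t^{3/2}v$ is a weak solution with zero initial momentum and with right-hand side $t^{3/2}(\dv F+f)+\frac32t^{1/2}v$, which is bounded in $L^r(0,1;L^r)$. By uniqueness, it is the solution given by Proposition \ref{pr:MR}. Thus $N_1(v)\leqslant C$, and Lemma \ref{lem:xi} completes the estimate.

For $T=\infty$ we continue $v$ beyond $t=1$ by Duhamel's formula. We then apply Proposition \ref{pr:MR}, with the weight $e^{\eta t}$, to $\min\{t,1\}^{3/2}v$.
\end{proof}

\section{Existence, uniqueness and optimality for the nonlinear problem}\label{sec:nl}

\subsection{Change of variables}
We use a volume preserving transformation of the kind introduced in \cite{IW} and applied to rigid bodies in \cite{T03}. We choose it so that it depends only on the current position of the bodies.

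For $\theta\in\R^M$ let $X_\theta$ be the time one flow of $\sum_i\theta_iW_i$, and let $J=\nabla X_\theta$. The map $X_\theta$ is a volume preserving diffeomorphism of $\Omega$, smooth in $(\theta,y)$ and equal to the identity near $\partial\Omega$. For $|\theta|\leqslant\theta_0$, with $\theta_0$ small, it is a rigid displacement on a fixed neighbourhood of each $\overline{S_k}$. The parameter $\theta$ is then a system of exponential coordinates for $(g_1,\dots,g_N)$ near the identity.

Given a curve $\theta(t)$, we set
\begin{equation}\label{piola}
u(t,X_{\theta(t)}(y))=J(t,y)v(t,y),\qquad c=J^{-1}\partial_tX_{\theta(t)}.
\end{equation}
Since $\det J=1$, the correspondence between $u$ and $v$ preserves divergence free fields. It also preserves rigidity in the bodies. The fields $J^{-1}\partial_{\theta_i}X_\theta$ belong to $\mv$ and equal $W_i$ at $\theta=0$. After decreasing $\theta_0$, the linear map $\theta'\mapsto\xi(c)$ therefore has a smooth inverse $\Lambda(\theta)$. The third line of \eqref{sys} says that $c=v$ in $\OS$, that is,
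\begin{equation}\label{ode}
\theta'=\Lambda(\theta)\xi(v),\qquad\theta(0)=0.
\end{equation}

The first and last lines of \eqref{sys} hold for some pressure if and only if
\[
\int_\Omega\rho\,\big(\partial_tu+(u\cdot\nabla)u\big)\cdot\phi+\int_\Omega\nabla u:\nabla\phi=0
\]
for all divergence free $\phi\in H^1_0(\Omega)^d$ which are rigid in each $S_k(t)$. We write $\phi\circ X_\theta=J\varphi$ with $\varphi\in\bH^2\cap H^1_0$, and we put $D_t=\partial_t+(v-c)\cdot\nabla$. The identity becomes
\[
\big(J^\top D_t(Jv),\varphi\big)+\int_\Omega\nabla(Jv)J^{-1}:\nabla(J\varphi)J^{-1}=0.
\]
The last integrand equals $\nabla v:\nabla\varphi$ wherever $J$ is locally a constant rotation, in particular near $\overline{\OS}\cup\partial\Omega$. After an integration by parts, the last integral is therefore $(\bA v+L_\theta v,\varphi)$. Here $L_\theta$ is a second order operator whose coefficients are smooth in $(\theta,y)$, vanish for $\theta=0$, and are supported in a fixed compact subset of $\OF$.

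Consequently, as long as $|\theta|\leqslant\theta_0$, strong solutions of \eqref{sys} correspond to functions $v$ in the class \eqref{loc} which solve \eqref{ode} and
\begin{equation}\label{NL}
\partial_tv+\bA v=\bP\big(\dv F(v)+f(v)\big),
\end{equation}
where
\begin{equation}\label{Ff}
F(v)=-v\otimes(v-c),\qquad f(v)=(I-J^\top J)D_tv-J^\top(D_tJ)v-L_\theta v.
\end{equation}
Since $v-c$ vanishes on $\overline{\OS}\cup\partial\Omega$, we have $F(v)(t)\in W^{1,r}_0(\OF)$.

We record two consequences of $|X_\theta(y)-y|+|J-I|\leqslant C|\theta|$. First, if $\|v(t)\|_\infty\leqslant\mu t^{-1/2}$, then \eqref{ode} gives $|\theta(t)|\leqslant C\mu\sqrt t$. For $t\leqslant R^2$, points are thus moved by at most $C\mu R$, and
\begin{equation}\label{equiv}
C^{-1}(1+\mu)^{-d/2}\|v\|_{\mx_T}\leqslant\|u\|_{\mx_T}\leqslant C(1+\mu)^{d/2}\|v\|_{\mx_T}.
\end{equation}
Second, if $v\in\bE_T$, then $\theta(t)=O(t^{3/4})$. For $\varphi\in\mv$ this gives
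\begin{equation}\label{ic2}
\int_\Omega\rho u\cdot\varphi-(v,\varphi)=\big(v,J^\top(\varphi\circ X_\theta)-\varphi\big)=O(t^{1/4})\qquad(t\to0).
\end{equation}

\subsection{Estimates of the nonlinear terms}
Write $\xi=\xi(v)$. By \eqref{ode}, $c$ and $\partial_tJ$ are linear in $\xi$, with coefficients which are smooth in $(\theta,y)$. Moreover $I-J^\top J$ and $\nabla J$ vanish at $\theta=0$. Hence
\begin{equation}\label{pt}
\begin{aligned}
|\dv F(v)|&\leqslant C(|v|+|\xi|)|\nabla v|,\\
|f(v)|&\leqslant C|\theta|\Big(|\partial_tv|+\mathbf 1_{\OF}|\nabla^2v|+(1+|v|+|\xi|)(|v|+|\nabla v|)\Big)+C|\xi||v|.
\end{aligned}
\end{equation}

\begin{proposition}\label{pr:NL}
There are $\gamma_*\in(0,1)$ and $C_N>0$, independent of $T\in(0,1]\cup\{\infty\}$, with the following property. If $\|v^1\|_{\bE_T},\|v^2\|_{\bE_T}\leqslant\gamma\leqslant\gamma_*$, then the corresponding solutions of \eqref{ode} satisfy $|\theta|<\theta_0$ on $(0,T)$, and
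\[
\big\|\big(F(v^1)-F(v^2),f(v^1)-f(v^2)\big)\big\|_{\bF_T}\leqslant C_N\gamma\|v^1-v^2\|_{\bE_T}.
\]
Moreover, $(F(v),f(v))\in\bF_T$ for every $v\in\bE_T$, of any size, such that $|\theta|\leqslant\theta_0$ on $(0,T)$.
\end{proposition}

\begin{proof}
Let $\|v\|_{\bE_T}\leqslant\gamma$. As long as $|\theta|\leqslant\theta_0$, we have
\begin{equation}\label{theta}
|\theta(t)|\leqslant C\int_0^t|\xi|\leqslant C\gamma\min\{t,1\}^{3/4}.
\end{equation}
This gives the first assertion when $\gamma_*$ is small.

Consider first the times $t\leqslant1$. By interpolation, $t\|v\|_{W^{1,r}}\leqslant C(t^{1/2}\|v\|_r+t^{3/2}\|v\|_{\bD^r})$, and the right-hand side has norm at most $C\gamma$ in $L^r(dt)$. Also $\|c\|_\infty\leqslant C\gamma t^{-1/4}$, so that $c$ has norm at most $C\gamma$ in $\mx_{\min\{T,1\}}$. By the Cauchy-Schwarz inequality, $F(v)$ has norm at most $C\gamma^2$ in $\my_{\min\{T,1\}}$. By \eqref{pt} and \eqref{theta},
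\begin{align*}
t^{3/2}\|\dv F(v)\|_r&\leqslant C\gamma\,t\|v\|_{W^{1,r}},\\
t^{3/4}\|f(v)\|_r&\leqslant C\gamma\Big(t^{3/2}\|\partial_tv\|_r+t^{3/2}\|v\|_{\bD^r}+\gamma\,t\|v\|_{W^{1,r}}+t^{1/2}\|v\|_r\Big).
\end{align*}
For $t\geqslant1$ we have $|\theta|+\|v\|_\infty\leqslant C\gamma$, so that
\[
\|\dv F(v)\|_r+\|f(v)\|_r\leqslant C\gamma\big(\|\partial_tv\|_r+\|v\|_{\bD^r}\big).
\]
Altogether $\|(F(v),f(v))\|_{\bF_T}\leqslant C(\gamma^2+\gamma^3)$, which proves the last assertion.

For two functions in the small ball, Gronwall's lemma gives
\[
|\theta^1(t)-\theta^2(t)|\leqslant C\int_0^t|\xi^1-\xi^2|\leqslant C\min\{t,1\}^{3/4}\|v^1-v^2\|_{\bE_T}.
\]
The expressions in \eqref{Ff} are sums of terms, each of which is a smooth function of $(\theta,y)$ times two or three factors taken among $\theta$, $\xi$, $v$ and the derivatives of $v$. These products are the ones listed in \eqref{pt}, and we have estimated them factor by factor. When we take the difference in one factor, the same bound holds with one power of $\gamma$ replaced by $\|v^1-v^2\|_{\bE_T}$. The difference of the smooth coefficients contributes an additional factor $C\|v^1-v^2\|_{\bE_T}$. This gives the Lipschitz estimate.
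\end{proof}

We now decrease $\gamma_*$ so that $C_LC_N\gamma_*\leqslant1/2$. We denote by $\mathcal N_{m_0}(v)$ the weak solution of \eqref{lin} with data $(m_0,F(v),f(v))$. On the ball of radius $\gamma_*$ in $\bE_T$,
\begin{equation}\label{contr}
\|\mathcal N_{m_0}(v^1)-\mathcal N_{m_0}(v^2)\|_{\bE_T}\leqslant\tfrac12\|v^1-v^2\|_{\bE_T}.
\end{equation}

The next result shows that the norm of $\mx_T$ alone puts a solution in this framework.

\begin{proposition}\label{pr:apriori}
Let $u$ be a strong solution of \eqref{sys} with $\mu=\lim_{T\to0}\|u\|_{\mx_T}<\infty$. For small $T$ we have $v\in\bE_T$ and $v=\mathcal N_{\widetilde m_0}(v)$ for some $\widetilde m_0\in\BMO^{-1}$. If $\mu\leqslant1$, then $\lim_{T\to0}\|v\|_{\bE_T}\leqslant C\mu$.
\end{proposition}

\begin{proof}
By continuity of the $g_k$, the curve $\theta$ is defined near $t=0$ and tends to $0$ there. By \eqref{equiv}, $\|v\|_{\mx_T}<\infty$ for small $T$. We use \eqref{pt}, the bounds $|\xi|\leqslant C\|v\|_\infty$ and $\|v\|_{W^{1,r}}\leqslant C\|v\|_\infty^{1/2}\|v\|_{\bD^r}^{1/2}$, and Young's inequality. For every $\alpha>0$ they give
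\begin{equation}\label{cubic}
\|\dv F(v)+f(v)\|_r\leqslant(C|\theta|+\alpha)\big(\|\partial_tv\|_r+\|v\|_{\bD^r}\big)+C_\alpha\|v\|_\infty^3.
\end{equation}
Let $\chi(t)=(t-s)_+^{3/2}$ with $0<s<T$. We apply Proposition \ref{pr:MR} on $(0,T)$, with $p=q=r$, to the function $\chi v$, all of whose norms are finite. Note that $\chi\|v\|_\infty^3\leqslant\|v\|_{\mx_T}^3$ and $\chi'\|v\|_\infty\leqslant\frac32\|v\|_{\mx_T}$. If we fix $\alpha$ small and then take $T$ small, the first term in \eqref{cubic} is absorbed. Letting $s\to0$, we find
\begin{equation}\label{NT}
N_T(v)\leqslant C\big(\|v\|_{\mx_T}+\|v\|_{\mx_T}^3\big),
\end{equation}
with $C$ independent of $T$ and of the solution.

Since $\theta=O(t^{1/2})$ and $\|v\|_\infty=O(t^{-1/2})$, estimates \eqref{pt} and \eqref{NT} show that $tf(v)\in L^r(0,T;L^r)$. Moreover $\xi\in L^2(0,T)$, because $v$ is square integrable in space-time. Thus $c\in\mx_T$ and $F(v)\in\my_T$. Lemma \ref{lem:xi} now gives $\xi=O(t^{-3/16})$. Hence $v\in\bE_T$, and $t^{1/4}\xi(t)\to0$ as $t\to0$. Together with \eqref{equiv} and \eqref{NT}, this proves the last assertion.

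By Proposition \ref{pr:NL}, $(F(v),f(v))\in\bF_T$. By Theorem \ref{th:E}, $v-\mathcal N_0(v)$ belongs to $\bE_T$ and solves the homogeneous linear equation on $(0,T]$. We continue it to $(0,1]$ by the semigroup, which gives an element of $\mx_1$. Theorem \ref{th:lin}(ii) then provides $\widetilde m_0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:nl}}
By \eqref{contr}, if $\gamma=2\|\mathcal N_{m_0}(0)\|_{\bE_T}\leqslant\gamma_*$, then $\mathcal N_{m_0}$ is a contraction of the closed ball of radius $\gamma$ in $\bE_T$. Its fixed point solves \eqref{NL}, so it defines a strong solution of \eqref{sys}. By \eqref{weak} and \eqref{ic2}, this solution has initial momentum $m_0$.

(i) Take $T=\infty$ and $4C_L\gamma_0\leqslant\gamma_*$. Then $\gamma\leqslant2C_L\|m_0\|_{\BMO^{-1}}$. The stated estimate follows from $\|v\|_{\bE_\infty}\leqslant\gamma$, \eqref{equiv} and \eqref{theta}.

(ii) We have $\mathcal N_{m_2}(0)=e^{-t\bA}v_0$ with $v_0=\bP(\rho_0^{-1}m_2|_\Omega)\in\bH^r$. Analyticity and \eqref{smooth} give $\|\mathcal N_{m_2}(0)\|_{\bE_T}\leqslant CT^{1/4}\|v_0\|_r$. Hence $\gamma\leqslant4C_L\gamma_0\leqslant\gamma_*$ for small $T$.

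(iv) By Proposition \ref{pr:apriori} and \eqref{ic2}, the solution has initial momentum $\widetilde m_0$.

(iii) Choose $\gamma_1\leqslant1$ such that $C\gamma_1<\gamma_*$, where $C$ is the constant of Proposition \ref{pr:apriori}. By \eqref{equiv}, we can decrease $\gamma_0$ so that the solutions in (i) and (ii) satisfy $\lim_{T\to0}\|u\|_{\mx_T}\leqslant\gamma_1$.

Let $u$ be any strong solution with this property and with initial momentum $m_0$. Then $\widetilde m_0=m_0$ on $\mv$, and by density on $\bH^2\cap H^1_0$. So, for small $T$, $v$ is a fixed point of $\mathcal N_{m_0}$ in the ball of radius $\gamma_*$ of $\bE_T$. By \eqref{contr}, two such solutions coincide near $t=0$.

Suppose that they coincide up to a time $t_0>0$ interior to their common interval of existence. Both are continuous and bounded near $t_0$, since $r>d+1$. If we take $t_0$ as the origin of time, they have the same initial momentum, and their $\mx_T$ norms tend to $0$ with $T$. The previous argument, applied to the configuration at time $t_0$, shows that they coincide beyond $t_0$. \qed

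\subsection{Proof of Theorem \ref{th:pq}}
Let $v$ satisfy $\|v\|_{\bE_\infty}\leqslant\gamma\leqslant\gamma_*$ and $\|v\|_{\bW}<\infty$. We claim that
\begin{equation}\label{tame}
\big\|e^{\eta t}\big(\dv F(v)+f(v)\big)\big\|_{L^p(0,\infty;L^q)}\leqslant C\gamma\|v\|_{\bW}.
\end{equation}
We use Hedberg's optimization argument \cite{Hed} in the time variable. Let $z=e^{\eta t}v$, so that $\|z(t)\|_\infty\leqslant C\gamma\max\{1,t^{-1/2}\}$, and let
\[
H(t,y)=\sup_{\tau>0}\frac1\tau\int_t^{t+\tau}|\partial_sz(s,y)|\,ds.
\]
Comparing $z(t)$ with $z(t+\tau)$, we get $|z|\leqslant C\gamma\tau^{-1/2}+\tau H$ for $0<\tau\leqslant1$. We take $\tau=(\gamma/H)^{2/3}$ where $H\geqslant\gamma$, and $\tau=1$ elsewhere. In both cases
\[
|z|^3\leqslant C\gamma^2(H+|z|).
\]
By the vector-valued maximal inequality of Fefferman and Stein \cite{FS}, $\|H\|_{L^p(L^q)}\leqslant C\|\partial_tz\|_{L^p(L^q)}$. Therefore
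\[
\|z\|^3_{L^{3p}(0,\infty;L^{3q})}\leqslant C\gamma^2\|v\|_{\bW}.
\]
By the H\"older and Gagliardo-Nirenberg inequalities,
\[
e^{\eta t}\big\|(|v|+|\xi|)(|v|+|\nabla v|)\big\|_q\leqslant C\|z\|_{3q}\|z\|_{W^{1,3q/2}}\leqslant C\|z\|_{3q}^{3/2}\|z\|_{\bD^q}^{1/2}.
\]
The right-hand side has norm at most $C\gamma\|v\|_{\bW}$ in $L^p(0,\infty)$. The remaining terms in \eqref{pt} are linear in $v$ and carry the factor $|\theta|\leqslant C\gamma$. This proves \eqref{tame}.

Now let $m_0=\rho_0u_0$, $v^0=0$ and $v^{j+1}=\mathcal N_{m_0}(v^j)$. These iterates stay in the ball of radius $2C_L\gamma_2$ of $\bE_\infty$, and they converge to the solution. If $\|v^j\|_{\bW}<\infty$, then by \eqref{tame} and the uniqueness of weak solutions, $v^{j+1}$ is the solution given by Proposition \ref{pr:MR}. Hence
\[
\|v^{j+1}\|_{\bW}\leqslant C\|u_0\|_{(\bH^q,\bD^q)_{1-1/p,p}}+C\gamma_2\|v^j\|_{\bW}.
\]
We choose $\gamma_2$ so that $C\gamma_2\leqslant1/2$. The iterates then satisfy the required bound uniformly in $j$, and so does their limit, by weak compactness. \qed

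\subsection{Proof of Theorem \ref{th:ill}}
Write $\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi,0,\dots,0)$. This field is the divergence of $\psi$ times a constant skew-symmetric matrix. Fix $\chi\in C_c^\infty(\OF)$ with $\int\chi^2=4$, and set
\[
\psi_n(t,x)=n^{-1/2}\chi(x)\sum_{k=n+1}^{2n}e^{-4^kt}\sin(2^kx_1),\qquad V_n=\nabla^\perp\psi_n.
\]

\emph{Step 1: the data.} The $j$-th Littlewood-Paley block of $\chi\sin(2^kx_1)$ is bounded by $C2^{-|j-k|}$. So the norm of $V_n(0)$ in $B^{-1}_{\infty,s}$ is at most $Cn^{1/s-1/2}$, which tends to $0$ for $s>2$.

On a cube of side $R$, the terms of $\psi_n(0)$ with $2^kR\leqslant1$ have total oscillation at most $C\sum2^kR\leqslant C$. The sum of the other terms has bounded mean square. Indeed, for $k>l$ the mean of $\sin(2^kx_1)\sin(2^lx_1)$ over the cube is $O(2^{-k}R^{-1})$. Hence $\|V_n(0)\|_{\BMO^{-1}}\leqslant C$. We take $u_0^n=aV_n(0)$, where $a>0$ is small and independent of $n$.

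\emph{Step 2: the solutions.} We have $|(\partial_t-\Delta)\psi_n|\leqslant C\sum_{k>n}2^ke^{-4^kt}$. Thus $V_n$ is the weak solution of \eqref{lin} with data $(V_n(0),F_n,0)$, where $\|F_n\|_{\my_1}\leqslant C2^{-n}$. Let $v_n$ be the solution of \eqref{NL} with initial momentum $u_0^n$. By Theorem \ref{th:lin}(i), Theorem \ref{th:E} and Proposition \ref{pr:NL},
\begin{equation}\label{close}
\|V_n\|_{\mx_1}\leqslant C,\qquad\|v_n\|_{\bE_1}\leqslant Ca,\qquad\|v_n-aV_n\|_{\mx_1}\leqslant Ca^2+C2^{-n}.
\end{equation}

\emph{Step 3: the mean flow.} Let $\varphi=\nabla^\perp(\widetilde\chi\,x_1x_2)$, where $\widetilde\chi\in C_c^\infty(\OF)$ equals $1$ near the support of $\chi$. For each $t\in(0,1)$,
\[
\int_0^t\!\!\int V_n\otimes V_n:\nabla\varphi=\int_0^t\!\!\int\big(|\partial_1\psi_n|^2-|\partial_2\psi_n|^2\big)\longrightarrow\frac14\int\chi^2=1.
\]
Indeed, the terms in which $\chi$ is differentiated tend to $0$ in $L^2$ of space-time, and $\int\chi^2\cos(2^kx_1)\cos(2^lx_1)$ equals $2+O(2^{-n})$ for $k=l$ and $O(2^{-n})$ for $k\neq l$.

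We insert $\varphi$ in \eqref{weak} for $v_n$. The term $\langle u_0^n,\varphi\rangle$ tends to $0$. By \eqref{close} and Proposition \ref{pr:NL}, the terms containing $\bA\varphi$, $c$ and $f(v_n)$ are bounded by $Cat^{1/8}$. By \eqref{close} again, the term containing $v_n\otimes v_n$ equals $a^2+O(a^3)+o(1)$. Therefore
\[
\liminf_{n\to\infty}\,(v_n(t),\varphi)\geqslant a^2-Ca^3-Cat^{1/8}.
\]
We fix first $a$ and then $t=t_0$ so small that the right-hand side is at least $a^2/2$. Since $\|u^n(t_0)\|_2$ is comparable with $\|v_n(t_0)\|_2$, the theorem follows. \qed

\end{document}
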